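\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ex}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\col}{^{\mathrm{col}}}
\newcommand{\pol}{^{\mathrm{pol}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
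\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\slim}{s-lim}

\title[Asymptotic completeness for Fermi fields]{On asymptotic completeness for weakly coupled Fermi fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a massive Fermi field in $d\geq3$ space dimensions, with an ultraviolet cutoff and a weak translation invariant polynomial self-interaction, is asymptotically complete in infinite volume. The interaction may polarize the vacuum, and the bound on the coupling constant depends neither on the energy nor on the number of particles. We also identify the first order of the unitary scattering matrix, and show that the class contains models with particle production.
\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{The completeness problem and its history}
A quantum field theory is asymptotically complete if each of its states decomposes into freely moving particles at large positive and negative times. Haag--Ruelle theory \cite{Ha,Ru} constructs states which behave in this way, and it extends to models with an ultraviolet cutoff \cite{Al,BDN}. The problem is to show that there are no other states. For $n$ non-relativistic particles it was solved in \cite{SS,Gr,De}. Those proofs need a quadratic kinetic energy and a fixed number of particles, and a field theory has neither. We refer to \cite[\S7.2]{BDN} and \cite{Kr} for accounts of this open problem.

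The published results for interacting massive fields fall into three groups. In the first, the interaction is confined to a bounded region. Completeness is then known at all energies for $P(\varphi)_2$ Hamiltonians \cite{DG} and for weakly coupled fermions \cite{BM1,BM2}. In the second, the model is translation invariant but the energy is restricted. This covers the two- and three-particle regions of weakly coupled $P(\varphi)_2$ models \cite{SZ,CD}, and the Nelson model below the two-boson threshold \cite{DyM}; see also \cite{FGS} for low energy Compton scattering. The third group consists of integrable models in one space dimension \cite{Le}, in which no particles are produced.

Weak coupling does not by itself remove the restriction on the energy. The perturbative proof of Iorio and O'Carroll \cite{IO} for $n$ particles requires a coupling constant which tends to zero as $n\to\infty$. The obstruction is physical: however weak the interaction, a particle inside a large enough cloud collides many times before it leaves.

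\subsection{What does this paper add?}
We solve the problem for weakly coupled massive fermions with an arbitrary ultraviolet cutoff in $d\geq3$ space dimensions, see Theorem \ref{thm:main}. An example is the Dirac field with a four-fermion interaction in $3+1$ dimensions. There is no volume cutoff and no counterterm, and one coupling constant serves for all energies. We know of no earlier publication which proves completeness at all energies for a translation invariant model with particle production.

We start from an idea of Cornean and Marcelli \cite{CM}, who study a Hartree non-linearity acting in a finite sample between two leads. They observe that Duhamel's formula closes on the part of the evolution which the interaction can see. This part solves a Volterra equation whose kernel is integrable in time, thanks to a dispersive estimate. The equation is therefore a contraction uniformly in time, and its solution determines the wave operator.

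A translation invariant theory has no sample, and we give its role to the configurations in which two particles are close to each other. The amplitude of these configurations again solves a closed Volterra equation with an integrable kernel. At energy $E$, however, the contraction constant is of order $|\lambda|E$. Our main step replaces the smallness of the whole kernel by the smallness of its tail. For this it is enough to know that, during a time $T$, the particles spend a time $\Or(T^{1/4})$ near each other. We obtain this bound from a virial identity for the energy and momentum densities. The Pauli principle controls its error terms uniformly in the number of particles.

Several other ingredients have precedents. The removal of vacuum polarization by a change of variables goes back to \cite{GS,Fa}. Pair amplitudes are used in \cite{DyG}, and the decay of the kernel between two overlapping pairs is the mechanism of \cite{IO}. Positive commutators entered many-body scattering in \cite{La}, and our observable is a relative of the interaction Morawetz functional of \cite{CKSTT}. For the non-linear Schr\"odinger equation, a weak Morawetz bound is combined with the tail of a dispersive kernel in \cite{DoM}. Lemma \ref{lem:three} is akin to the nearest neighbour inequality of \cite{LY}.

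The remainder of this section describes the model and states the results. Theorem \ref{thm:main} is proved in Section \ref{sec2}, and its corollaries in Section \ref{sec3}. Appendix \ref{Ap1} constructs the dynamics and the physical vacuum. Appendix \ref{Ap2} contains the dispersive estimate.

\subsection{The one-particle space and the interaction}
Fix $d\geq3$, a number $q\geq1$ of internal states, a mass $m>0$ and a cutoff $\kappa>0$. Put
\[
\omega_0(p):=\sqrt{m^2+|p|^2},\qquad B:=\{p\in\R^d:|p|\leq\kappa\}.
\]
Particles with momentum outside $B$ will not interact. They contribute a free tensor factor, which we omit. Thus the one-particle space is $\mathfrak h:=L^2(B;\C^q)$. We write $\F$ for its antisymmetric Fock space, $\Omega$ for the Fock vacuum, $N$ for the number operator and $\A$ for the CAR algebra over $\mathfrak h$. Internal indices, and sums over them, are suppressed throughout.

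The formal Hamiltonian is $\dG(\omega_0)+\lambda V$, where $\lambda\in\R$ and
\begin{equation}\label{eq:V}
V=\sum_{k,l}\int\di p\,\di p'\,V_{kl}(p;p')\,\delta\Big(\sum_ip_i-\sum_jp_j'\Big)\,a^*(p_1)\cdots a^*(p_k)\,a(p_1')\cdots a(p_l').
\end{equation}
The sum is finite and $k+l\geq2$ is even. Each $V_{kl}$ is smooth on $\R^{d(k+l)}$, supported in $B^{k+l}$, and antisymmetric in both groups of variables. We require $V$ to be formally symmetric.

A \emph{symmetry} is a unitary $(Uf)(p)=\mathsf u(p)f(O^{-1}p)$ on $\mathfrak h$, with $O\in O(d)$ and $\mathsf u\colon B\to U(q)$ continuous, such that the substitution $a^*(f)\mapsto a^*(Uf)$ leaves \eqref{eq:V} unchanged. The only purpose of the next condition is to keep the interaction from splitting the $q$ internal states.

\begin{assumption}\label{as:main}
Either $V_{kl}=0$ whenever $\min(k,l)\leq1$, or else for every $p\in B$ the matrices $\mathsf u(p)$ of the symmetries with $Op=p$ act irreducibly on $\C^q$.
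\end{assumption}

For $q=1$ this is no restriction. It also holds for $V=\int\di x:\!(\bar\psi\psi)^2(x)\!:$, where $\psi$ is the Dirac field in $d=3$ with a smooth real radial momentum cutoff. Indeed, gauge transformations and rotations about $p$ distinguish the four states of given charge and helicity. Charge conjugation and a reflection fixing $p$ permute these states transitively.

\subsection{The dynamics of the field}
The cutoff allows us to expand the field in a basis labelled by a lattice. Put $s:=2d+12$. In Appendix \ref{Ap1a} we choose units in which $\kappa\leq1/2$, and a number $0<\eta\leq1$. We also choose a smooth function on $\T^d=[-\pi,\pi]^d$, still called $\omega_0$, which equals $\sqrt{m^2+|p|^2}$ on $2B$ and is at least $m/2$ everywhere. Then $\F$ is a subspace of the Fock space $\tilde\F$ over $L^2(\T^d;\C^q)\cong\ell^2(\Z^d;\C^q)$, whose annihilation operators are
\[
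a_x:=(2\pi)^{-d/2}\int_{\T^d}\di p\,\ex^{\iu p\cdot x}a(p),\qquad x\in\Z^d.
\]
We fix a smooth radial function $0\leq\zeta\leq1$ on $\R^d$, equal to one on the unit ball and supported in the open ball of radius two. We set $\chi(p):=\zeta(p/\kappa)$ and $\tilde p:=p\,\chi(p)$. Thus $\dG(\tilde p)$ is the total momentum on $\F$. As usual, $\jb x:=(1+|x|^2)^{1/2}$.

A \emph{mode} is a site together with an internal index, and modes are ordered lexicographically. A \emph{monomial} is a Wick ordered product $\mu=a_I^*a_J$ over two finite sets of modes. Its \emph{type} is $(|I|,|J|)$. We write $|\mu|:=|I\cup J|$, we let $\diam\mu$ be the diameter of its set of sites, and $\mu_x$ is its translate by $x$. An \emph{interaction} is a formal series $A=\sum_x\sum_\mu A_\mu\mu_x$, where $\mu$ runs over the non-constant even monomials whose first site is $0$. For $2\leq\varrho\leq5$ let
\[
\norm A_\varrho:=\sum_\mu|A_\mu|\,\varrho^{|\mu|}(1+\eta\diam\mu)^s,
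\]
and let $\norm A'_\varrho$ be the same sum with an additional factor $|\mu|$. These norms are finite for $V$ and for $\dG(\omega_0)$.

Even monomials without a common mode commute. If $\mu$ and $\nu$ have $n$ modes in common, then $\mu\nu$ is a sum of at most $2^n$ signed monomials in the $|\mu|+|\nu|-n$ modes involved. At most $|\mu||\nu|$ translates of $\nu$ meet $\mu$. Hence, discarding constant terms,
\begin{equation}\label{eq:comm}
\norm{[A_1,A_2]}_\varrho\leq2\norm{A_1}'_\varrho\norm{A_2}'_\varrho,\qquad\norm A'_{\varrho'}\leq\frac{C}{\varrho-\varrho'}\norm A_\varrho\quad(\varrho'<\varrho).
\end{equation}
As we recall in Appendix \ref{Ap1d}, the derivation $\iu[\dG(\omega_0)+\lambda V,\cdot\,]$ generates a group $\tau_t^\lambda$ of automorphisms of $\A$. This is the infinite volume dynamics.

Constants $c,C>0$ may depend on $d,q,m,\kappa,V$, and $C_E$ may also depend on an energy $E$. All of them are uniform in small $\lambda$.

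\subsection{The physical vacuum}
We call $\mu$ a \emph{collision monomial} if its type $(k,l)$ satisfies $k,l\geq2$. An interaction $A$ is the sum of its collision part $A\col$, its part of type $(1,1)$, and a remainder $A\pol$. The remainder polarizes the vacuum and the one-particle states. The next lemma, proved in Appendix \ref{Ap1}, removes it.

\begin{lemma}\label{lem:vac}
Let Assumption \ref{as:main} hold and let $|\lambda|$ be small. There are a real function $\omega$ on $\T^d$, a symmetric interaction $W=W\col$ and an automorphism $\alpha_\lambda$ of $\A$ with the following properties.

\noindent{\rm(i)} $\norm{\dG(\omega-\omega_0)}_4\leq C|\lambda|$, $\ \norm{W-\lambda V\col}_4\leq C\lambda^2$, and $[W,\dG(\tilde p)]=0$.

\noindent{\rm(ii)} The operators $H_0:=\dG(\omega)$ and $H:=H_0+W$ are self-adjoint on $D(N)\subset\tilde\F$, and $\F$ reduces them. Moreover $D(H^2)=D(N^2)$, $H\geq\frac m4N$, and $c\norm{N\psi}\leq\norm{H\psi}\leq C\norm{N\psi}$.

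\noindent{\rm(iii)} The map $\lambda\mapsto\alpha_\lambda$ is strongly continuous, $\alpha_0$ is the identity, and
\[
\alpha_\lambda(\tau_t^\lambda(O))=\ex^{\iu tH}\alpha_\lambda(O)\ex^{-\iu tH},\qquad O\in\A.
\]
If $V=V\col$, then $\omega=\omega_0$, $W=\lambda V$ and $\alpha_\lambda$ is the identity.
\end{lemma}

Thus $\jb{\Omega,\alpha_\lambda(\cdot)\Omega}$ is a gapped ground state of $\tau^\lambda$, which continues the Fock vacuum. Its GNS triple is $(\F,\alpha_\lambda,\Omega)$ and its Hamiltonian is $H$. The vectors $a^*(f)\Omega$ are exact one-particle states with energy $\omega$.

\subsection{The main results}
Let $\Pi_E$ be the spectral projection of $H|_\F$ for $[0,E]$, and put $\F_E:=\Pi_E\F$.

\begin{theorem}\label{thm:main}
Let $d\geq3$ and let Assumption \ref{as:main} hold. There is $\lambda_0>0$, depending only on $d,q,m,\kappa$ and $V$, such that the following is true for $|\lambda|<\lambda_0$.

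\noindent{\rm(a)} For every $E<\infty$ and $\Psi\in\F_E$,
\[
\int_\R\di t\sum_{x,y}\jb{x-y}^{-2d}\norm{a_xa_y\ex^{-\iu tH}\Psi}^2\leq C_E\norm\Psi^2.
\]
{\rm(b)} The wave operators $\Omega_\pm:=\slim_{t\to\pm\infty}\ex^{\iu tH}\ex^{-\iu tH_0}$ exist and are unitary on $\F$. Hence, for either sign, the Haag--Ruelle states
\[
\lim_{t\to\pm\infty}\prod_{j=1}^n\Big(\ex^{\iu tH}a^*(\ex^{-\iu t\omega}f_j)\ex^{-\iu tH}\Big)\Omega=\Omega_\pm a^*(f_1)\cdots a^*(f_n)\Omega,\qquad n\geq0,\ f_j\in\mathfrak h,
\]
span a dense subspace of the physical Hilbert space.

\noindent{\rm(c)} The operators $\Omega_\pm$ commute with the momentum and satisfy $H\Omega_\pm=\Omega_\pm H_0$. The spectrum of $H$ on $\F\ominus\C\Omega$ is purely absolutely continuous, and $\mathcal S:=\Omega_+^*\Omega_-$ is unitary.
\end{theorem}

\begin{remark}
We comment on the scope of the theorem.
\begin{itemize}
\item The cutoff is arbitrary, but $\lambda_0$ depends on it. We make no claim about the limit $\kappa\to\infty$.
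\item The condition $d\geq3$ makes the Volterra kernel integrable, and it enters two Hardy type inequalities. For $d\leq2$ an arbitrarily weak attraction can bind two particles.
\item Fermi statistics is essential in Lemma \ref{lem:three}, and momentum conservation in Proposition \ref{prop:virial}. Bosons, and lattice models with Umklapp processes, are not covered.
\end{itemize}
\end{remark}

The first corollary shows that the scattering is not trivial.

\begin{corollary}\label{cor:born}
Under the hypotheses of Theorem \ref{thm:main}, let $\Phi,\Psi\in\F$ contain finitely many particles. Then
\begin{equation}\label{eq:born}
\lim_{\lambda\to0}\frac{\jb{\Phi,(\mathcal S-1)\Psi}}{\lambda}=-\iu\int_\R\di t\,\jb{\ex^{-\iu t\dG(\omega_0)}\Phi,V\col\ex^{-\iu t\dG(\omega_0)}\Psi}.
\end{equation}
Suppose that $V_{k2}(p;p')\neq0$ for some $k\geq2$, at a point where $p_1'\neq p_2'$ and where momentum and free energy are conserved. Then $\mathcal S-1$ has a non-zero matrix element from two to $k$ particles for all small $\lambda\neq0$.
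\end{corollary}

For $\kappa>\sqrt3\,m$ this condition can be met with $k=4$, and then particles are produced. The second corollary concerns particles with a non-quadratic kinetic energy. In contrast with \cite{IO}, the threshold is independent of their number.

\begin{corollary}\label{cor:nbody}
Let $V$ consist of a single term of type $(2,2)$, given by the two-particle operator $v$. For $|\lambda|<\lambda_0$ and every $n$, the wave operators between
\[
\sum_{i=1}^n\sqrt{m^2-\Delta_i}+\lambda\sum_{i<j}v_{ij}\qquad\text{and}\qquad\sum_{i=1}^n\sqrt{m^2-\Delta_i}
\]
exist and are unitary on $\bigwedge^nL^2(\R^d;\C^q)$.
\end{corollary}

\section{Proof of Theorem \ref{thm:main}}\label{sec2}

\subsection{The pair amplitude}
Let $\mathcal K:=\ell^2(\Z^{2d};\C^{q^2}\otimes\tilde\F)$, with variables $(x,y)$ and dual variables $(p_1,p_2)$, and write $r:=x-y$. The operators $N,H_0,H$ act on the values of an element of $\mathcal K$. They commute with all operators acting on $(x,y)$. Define
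\[
u_\psi(x,y):=a_xa_y\psi,\qquad G\psi:=\jb r^{-d}u_\psi.
\]
Then $\norm{u_\psi}\leq\norm{N\psi}$ and $\norm{G\psi}\leq C\norm{N^{1/2}\psi}$. If $\psi\in\F$, the Fourier transform of $u_\psi$ is supported in $B\times B$.

We shall use the elementary bounds
\begin{equation}\label{eq:elem}
\Big\|\sum_xa_x^*\phi_x\Big\|^2\leq\sum_x\norm{(N+1)^{1/2}\phi_x}^2,\qquad\norm{(N+1)^{1/2}\mu\phi}^2\leq(1+|\mu|)\norm{(N+1)^{1/2}\phi}^2.
\end{equation}
The first is dual to $\sum_x\norm{a_x\psi}^2=\norm{N^{1/2}\psi}^2$. For a pair $P=a_za_{z'}$ of annihilation operators, the definition of $G$ gives
\begin{equation}\label{eq:pair}
\sum_x\norm{N^nP_x\psi}^2\leq\jb{z-z'}^{2d}\norm{N^nG\psi}^2,\qquad n=0,1.
\end{equation}
A collision monomial has the form $P'^*\nu P$, with two such pairs and $\norm\nu\leq1$. Therefore
\begin{equation}\label{eq:form}
|\jb{\phi,A\psi}|\leq C\norm A_4\norm{G\phi}\norm{G\psi}\qquad\text{if }A=A\col.
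\end{equation}
In particular, $W$ sees a state $\psi$ only through $G\psi$.

\subsection{The closed Volterra equation}
Put $\Sigma:=\omega(p_1)+\omega(p_2)$ and $j_x:=[a_x,W]$. For $\psi\in D(N^2)$, commuting $H$ to the left gives
\begin{equation}\label{eq:pull}
u_{H\psi}=(H+\Sigma)u_\psi+F_\psi,\qquad F_\psi(x,y):=j_xa_y\psi-j_ya_x\psi+\{a_x,j_y\}\psi.
\end{equation}
Let $K(t):=\ex^{-\iu t\Sigma}\chi(p_1)\chi(p_2)$. For $\Psi\in\F_E$ and $\Psi_t:=\ex^{-\iu tH}\Psi$ we obtain
\begin{equation}\label{eq:volterra}
u_{\Psi_t}=\ex^{-\iu tH}K(t)u_\Psi-\iu\int_0^t\di t'\,\ex^{-\iu(t-t')H}K(t-t')F_{\Psi_{t'}}.
\end{equation}
All collisions among the other particles are contained in the unitary factor $\ex^{-\iu(t-t')H}$, which drops out of every norm. The next lemma shows that the equation closes on $G\Psi_t$, with an integrable kernel.

\begin{lemma}\label{lem:kernel}
Let $1<\beta\leq3/2$ and $\gamma>\beta$. With constants depending on $\beta$ and $\gamma$,
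\begin{align}
\int_\R\di t\,\norm{\jb r^{-\gamma}K(t)u}^2&\leq C\norm u^2,&&u\in\mathcal K,\label{eq:free}\\
\norm{\jb r^{-\gamma}K(t)F_\psi}&\leq C|\lambda|\jb t^{-\beta}\norm{(N+1)G\psi},&&\psi\in D(N^2).\label{eq:kernel}
\end{align}
Moreover, $\norm{\jb r^{-d}F_\psi}\leq C|\lambda|\norm{G\psi}$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:disp} gives $\norm{\jb r^{-\gamma}K(t)K(t')^*\jb r^{-\gamma}}\leq C\jb{t-t'}^{-\beta}$. The $TT^*$ argument and Young's inequality then yield \eqref{eq:free}.

The graded commutator with $a_x$ deletes $a_x^*$ from a monomial. So each monomial $\mu$ of $W$ contributes to $j_xa_y\psi$ at most $|\mu|$ terms of the form $\pm W_\mu\,(a_z^*\nu P)_x\,a_y\psi$, where $P$ is a pair of annihilation operators of $\mu$. Let $k_t$ be the convolution kernel of $\ex^{-\iu t\omega}\chi$, and put $\tilde a_y:=\sum_{y'}k_t(y-y')a_{y'}$. Apart from the coefficient, $K(t)$ maps such a term to
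\[
\sum_{x'}k_t(x-x')\,a^*_{x'+z}\,\nu_{x'}\,\tilde a_yP_{x'}\psi.
\]
By \eqref{eq:elem}, the squared norm of this vector is at most
\[
(1+|\mu|)\sum_{x'}|k_t(x-x')|^2\,\norm{(N+1)^{1/2}\tilde a_yP_{x'}\psi}^2.
\]
We multiply by $\jb{x-y}^{-2\gamma}$ and sum in three steps. The sum over $x$ gives a factor $C\jb t^{-2\beta}$ by Lemma \ref{lem:disp}. For the sum over $y$ we use $\sum_y\norm{(N+1)^{1/2}\tilde a_y\phi}^2\leq\norm{N\phi}^2$. For the sum over $x'$ we use \eqref{eq:pair}. The result is
\[
C|\mu|\jb{\diam\mu}^{2d}\jb t^{-2\beta}\norm{NG\psi}^2.
\]
The term $j_ya_x\psi$ is symmetric to this one.

To $\{a_x,j_y\}\psi$ the monomial $\mu$ contributes at most $|\mu|^2$ terms. Each is supported on a single value of $r$, where it equals $\pm W_\mu(\nu P)_y\psi$. By \eqref{eq:pair} its norm in $\mathcal K$ is at most $|W_\mu|\jb{\diam\mu}^d\norm{G\psi}$, and Lemma \ref{lem:disp} supplies the factor $\jb t^{-\beta}$. Since $\norm W_4\leq C|\lambda|$, summation over $\mu$ proves \eqref{eq:kernel}.

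The last assertion follows from the same decomposition, because $\norm{(a_z^*\nu P)_xa_y\psi}\leq\norm{P_x\psi}$ and $\sum_y\jb{x-y}^{-2d}<\infty$.
\end{proof}

We use \eqref{eq:volterra} in Laplace transformed form. Write $R(z):=(H-z)^{-1}$ and $R_0(z):=(H_0-z)^{-1}$, as operators on $\F$. The following notation is kept for the whole section:
\begin{equation}\label{eq:setup}
E\geq1,\quad\Psi\in\F_E,\quad\norm\Psi=1,\quad z=\xi+\iu\eps,\quad|\xi|\leq E+1,\quad0<\eps\leq1.
\end{equation}

\begin{proposition}\label{prop:volterra}
Let $\beta,\gamma$ be as in Lemma \ref{lem:kernel}, and let $\psi=R(z)\Psi$ with \eqref{eq:setup}. Then for $t\geq0$,
\begin{equation}\label{eq:tail}
\norm{\jb r^{-\gamma}K(t)u_\psi}\leq CE\big(\eps^{-1/2}+|\lambda|\jb t^{1-\beta}\norm{G\psi}\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:pull} we have $(H+\Sigma-z)u_\psi=u_\Psi-F_\psi$. Multiply this identity by $\jb r^{-d}$. The operator $\jb r^{-d}\Sigma\jb r^d$ is bounded, so Lemma \ref{lem:vac}(ii) and the last assertion of Lemma \ref{lem:kernel} give
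\begin{equation}\label{eq:NG}
\norm{(N+1)G\psi}\leq C\norm{(H+1)G\psi}\leq CE(1+\norm{G\psi}).
\end{equation}
Since $K(0)u_\psi=u_\psi$, the same identity also gives
\[
K(t)u_\psi=\iu\int_0^\infty\di t'\,\ex^{-\iu t'(H-z)}K(t+t')(u_\Psi-F_\psi).
\]
After multiplication by $\jb r^{-\gamma}$, the first term has norm at most $C\eps^{-1/2}\norm{u_\Psi}\leq CE\eps^{-1/2}$, by \eqref{eq:free} and the Cauchy--Schwarz inequality. For the second term we integrate \eqref{eq:kernel} and insert \eqref{eq:NG}.
\end{proof}

Our aim is to bound
\[
Q_E(\eps):=\sup_{\xi\in\R}\,\eps\norm{GR(\xi+\iu\eps)\Pi_E}^2
\]
uniformly in $\eps>0$. The ranges $\eps>1$ and $|\xi|>E+1$ contribute at most $C_E$, so only \eqref{eq:setup} matters. For $t=0$ and $\gamma=d$, inequality \eqref{eq:tail} reads $\norm{G\psi}\leq CE\eps^{-1/2}+CE|\lambda|\norm{G\psi}$. This is the analogue of the contraction in \cite{CM}, and it settles the question when $|\lambda|E$ is small. To reach all energies, we first prove the weaker bound $Q_E(\eps)\leq C_E\eps^{-1/4}$.

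\subsection{Weights and a three-particle inequality}
Let $0<\theta\leq1/2$ and $1\leq L\leq T$. Until $\theta$ is fixed, constants are independent of $\theta,L,T$ unless they are written $C_\theta$. For $r\in\R^d$ define
\[
g(r):=\jb r^{-\theta}\jb{r/L}^{\theta-3/4},\qquad b(r):=r\,g(r)\,\zeta(r/T),\qquad\tilde g(r):=g(r)\big(\theta\jb r^{-2}+(L+|r|)^{-2}\big).
\]
These functions satisfy
\begin{gather}
\jb r^{-3/4}\leq g\leq\min\big(\jb r^{-\theta},L\jb r^{-3/4}\big),\quad g(r+n)\leq C\jb ng(r),\quad\tilde g(r+n)\leq C\jb n^3\tilde g(r),\label{eq:g}\\
|b|\leq CLT^{1/4},\qquad|\nabla b|\leq Cg,\qquad|\nabla^3b|+|\nabla g^{1/2}|^2\leq C\tilde g,\label{eq:b}\\
\nabla b\geq\tfrac14g-CLT^{-3/4}\quad\text{as symmetric matrices}.\label{eq:convex}
\end{gather}
The bounds \eqref{eq:g} are immediate. For \eqref{eq:b}, note that $k\geq1$ derivatives of $\jb r^{-\theta}$ produce a factor $\Or(\theta\jb r^{-k})$. On the other two factors of $g(r)\zeta(r/T)$ they produce a factor $\Or((L+|r|)^{-k})$. For $|r|\leq T$ the eigenvalues of $\nabla b$ are $g$ and $g+r\cdot\nabla g\geq g/4$, while $g\leq LT^{-3/4}$ for $|r|\geq T$. This gives \eqref{eq:convex}.

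Let $\mathbf e_j$ be the coordinate vectors. Define the relative gradient on $\mathcal K$ by
\[
(\partial_ju)(x,y):=u(x+\mathbf e_j,y-\mathbf e_j)-u(x,y).
\]
For $u=u_\psi$ we introduce
\begin{gather*}
\mathcal D:=\norm{g^{1/2}\partial u}^2+\norm{g^{1/2}\jb r^{-1}u}^2,\qquad\mathcal E:=\norm{\tilde g^{1/2}u}^2,\\
\mathcal T:=\sum_{x,y,z}\jb{x-y}^{-2d}g(x-z)\norm{a_xa_ya_z\psi}^2.
\end{gather*}
The discrete Hardy inequality \cite{RoS} states that $\sum_x\jb x^{-2}|f(x)|^2\leq C\sum_{x,j}|f(x+\mathbf e_j)-f(x)|^2$ for $f\in\ell^2(\Z^d)$ and $d\geq3$. We apply it to $g^{1/2}u$ at fixed $x+y$, centred at a site nearest to $(x+y)/2$. Together with \eqref{eq:g} and \eqref{eq:b} this gives
\begin{equation}\label{eq:hardy}
\norm{G\psi}^2\leq\mathcal D\leq C\norm{g^{1/2}\partial u}^2+C\mathcal E,\qquad\mathcal E\leq\theta\mathcal D+L^{-\theta/2}\norm{\jb r^{-1-\theta/4}u}^2.
\end{equation}

The quantity $\mathcal T$ involves three particles, and $\mathcal D$ only two. Nevertheless, no factor $N$ appears in the next bound.

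\begin{lemma}\label{lem:three}
For all $\psi\in D(N^2)$ we have $\mathcal T\leq C_\theta\mathcal D$.
\end{lemma}

\begin{proof}
Let $\varphi\colon\Z^d\to[0,1]$ have finite support, let $p\in\T^d$, and put $c_x:=\varphi(x)\ex^{-\iu p\cdot x}a_x$. For $k\geq0$ let $c^k$ be the Fourier projection of $x\mapsto c_x$ onto the cube $2^{-k}[-\pi,\pi]^d$. The convolution kernel of this projection has $\ell^2$ norm $2^{-kd/2}$. Since $\norm{a(f)}=\norm f$, we get $\norm{c_x^k}\leq2^{-kd/2}$. This is where the Pauli principle enters. All the $c^k_x$ anticommute, so
\[
c_xc_y=\sum_{k\geq0}\Big(c_x^k\,(c^k-c^{k+1})_y-c_y^{k+1}(c^k-c^{k+1})_x\Big).
\]
For any vector $\Phi$, Plancherel's theorem gives
\[
\sum_x\norm{(c^k-c^{k+1})_x\Phi}^2\leq C4^k\sum_{x,j}\norm{(c_{x+\mathbf e_j}-c_x)\Phi}^2.
\]
Since $\sum_k2^{k(1-d/2)}<\infty$, we conclude that, uniformly in $n\in\Z^d$,
\[
\sum_x\norm{c_xc_{x+n}\Phi}^2\leq C\sum_{x,j}\norm{(c_{x+\mathbf e_j}-c_x)\Phi}^2.
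\]
Take $\Phi=\sum_zc_z\psi$, for each value of the internal index, and put $u^\varphi(x,z):=\varphi(x)\varphi(z)u(x,z)$. Then $(c_{x+\mathbf e_j}-c_x)\Phi=\sum_z\ex^{-\iu p\cdot(x+z)}(\partial_ju^\varphi)(x,z)$. Averaging over $p$ gives
\begin{equation}\label{eq:loc}
\sum_{x,z}\varphi(x)^2\varphi(x+n)^2\varphi(z)^2\norm{a_xa_{x+n}a_z\psi}^2\leq C\norm{\partial u^\varphi}^2.
\end{equation}

Let $\ell\in\{1,2,4,\dots\}$. We use \eqref{eq:loc} with $\varphi(x)=\zeta((x-x_0)/(d\ell))$ and sum over $x_0\in\ell\Z^d$. For $|n|\leq\ell$ this yields
\begin{equation}\label{eq:dyadic}
\sum_{|x-z|\leq\ell}\norm{a_xa_{x+n}a_z\psi}^2\leq C\sum_{|x-z|\leq5d\ell}\big(\norm{\partial u(x,z)}^2+\ell^{-2}\norm{u(x,z)}^2\big).
\end{equation}
Write $g(\ell)$ for the value of $g$ at radius $\ell$. If $\ell$ is the smallest admissible value with $\ell\geq\max(|n|,|x-z|)$, then $g(x-z)\leq C\jb ng(\ell)$. Moreover $\sum_n\jb n^{1-2d}<\infty$. Hence $\mathcal T$ is at most a constant times the sum over $\ell$ of the right-hand sides of \eqref{eq:dyadic}, each multiplied by $g(\ell)$. Finally $g(2\ell)\leq(2/5)^{\theta/2}g(\ell)$, so that
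\[
\sum_{5d\ell\geq|r|}g(\ell)\leq C_\theta\,g(r),\qquad\sum_{5d\ell\geq|r|}\ell^{-2}g(\ell)\leq C\jb r^{-2}g(r).\qedhere
\]
\end{proof}

\subsection{The virial estimate}
For a monomial $\mu$, let $\ell_\mu$ be one plus the largest distance of its sites from the origin.

\begin{lemma}\label{lem:prod}
Let each of the even monomials $\mu,\nu$ be of type $(1,1)$ or a collision monomial. Then
\begin{equation}\label{eq:prod1}
\sum_{x,y}|\jb{\phi,\mu_x\nu_y\psi}|\leq C|\mu||\nu|\,\norm{N\phi}\norm{N\psi}.
\end{equation}
If at least one of them is a collision monomial, then
\begin{equation}\label{eq:prod2}
\sum_{x,y}g(x-y)|\jb{\psi,\mu_x\nu_y\psi}|\leq C_\theta|\mu||\nu|(\ell_\mu\ell_\nu)^{2d+1}\,\mathcal D.
\end{equation}
\end{lemma}

\begin{proof}
If $\mu_x$ and $\nu_y$ have no common mode, their product is a signed monomial. We let one annihilation operator from each factor act on $\psi$, and move one creation operator from each factor to $\phi$. By the Cauchy--Schwarz inequality these terms contribute at most $\norm{u_\phi}\norm{u_\psi}$ to \eqref{eq:prod1}. There remain at most $|\mu||\nu|$ values of $x-y$, and each contributes at most $\norm{N^{1/2}\phi}\norm{N^{1/2}\psi}$.

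For \eqref{eq:prod2} we may assume, by taking adjoints, that $\mu$ is a collision monomial. When there is no common mode, we take two operators from $\mu_x$ and one from $\nu_y$ on each side. By \eqref{eq:g} these terms contribute at most $C(\ell_\mu\ell_\nu)^{2d+1}\mathcal T$.

When there is a common mode, $\mu_x\nu_y$ is a sum of at most two terms $P'^*OP$, where $\norm O\leq1$ and $P,P'$ are pairs of diameter at most $C\ell_\mu\ell_\nu$. This is clear if $\nu$ is a collision monomial. If $\nu_y=a_z^*a_{z'}$, it follows from
\[
\mu_x\nu_y=a_z^*\mu_xa_{z'}+[\mu_x,a_z^*]a_{z'},
\]
because the commutator deletes only one annihilation operator. By \eqref{eq:pair}, each such value of $x-y$ contributes at most $C(\ell_\mu\ell_\nu)^{2d}\norm{G\psi}^2$. Now use \eqref{eq:hardy} and Lemma \ref{lem:three}.
\end{proof}

Write $A\circ A':=\frac12(AA'+A'A)$, and let $1_0$ be the one-particle projection onto the site $0$. Define
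\[
\mathsf p:=\dG(\tilde p\circ1_0),\qquad\mathsf h:=\dG(\omega\circ1_0),\qquad\mathsf w:=\tfrac12\sum_\mu(W_\mu\mu+\overline{W_\mu}\mu^*).
\]
The translates of these bounded operators add up to $\dG(\tilde p)$, $H_0$ and $W$, respectively. By the \emph{size} of a series $\sum c_\mu\mu$ we mean $\sum|c_\mu||\mu|\ell_\mu^{2d+3}$. Thus $\mathsf p$ and $\mathsf h$ have size $\Or(1)$, and $\mathsf w$ has size $\Or(\lambda)$. Our observable is
\[
M:=\sum_{x,y}b(x-y)\cdot\mathsf p_x\circ(\mathsf h_y+\mathsf w_y).
\]
It contains the energy density, and not the particle density, because $N$ is not conserved. By \eqref{eq:prod1} and \eqref{eq:b}, $M$ is a symmetric form on $D(N)$ with
\begin{equation}\label{eq:Mbound}
|\jb{\phi,M\psi}|\leq CLT^{1/4}\norm{N\phi}\norm{N\psi}.
\end{equation}

\begin{proposition}\label{prop:virial}
There are $\theta,\lambda_0>0$ such that for $|\lambda|<\lambda_0$, $1\leq L\leq T$ and $\psi\in\F\cap D(N^2)$,
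\[
\jb{\psi,\iu[H,M]\psi}\geq c\norm{G\psi}^2-CL^{-\theta/2}\norm{\jb r^{-1-\theta/4}u_\psi}^2-CLT^{-3/4}\norm{N\psi}^2.
\]
\end{proposition}

\begin{proof}
The commutator is understood as a form. It can be computed term by term, since the densities preserve $D(N)$ and the sums converge absolutely by \eqref{eq:prod1}. Let $M_0$ be $M$ without $\mathsf w$. Then $\iu[H,M]=\iu[H_0,M_0]+\mathcal R$, where
\begin{gather*}
\mathcal R=\sum_{x,y}b(x-y)\cdot\big(\mathsf q^1_x\circ\mathsf w_y+\mathsf q^2_x\circ(\mathsf h_y+\mathsf w_y)+\mathsf p_x\circ\mathsf q^3_y\big),\\
\mathsf q^1:=\iu[H_0,\mathsf p],\qquad\mathsf q^2:=\iu[W,\mathsf p],\qquad\mathsf q^3:=\iu[W,\mathsf h]+\iu[H,\mathsf w].
\end{gather*}

\emph{Step 1: the interacting terms.} Commutation with a one-body operator preserves types, and a product of collision monomials is a sum of collision monomials. So $\mathsf q^1$ is of type $(1,1)$, while $\mathsf q^2$ and $\mathsf q^3$ consist of collision monomials. By the counting behind \eqref{eq:comm} and by Lemma \ref{lem:vac}(i), their sizes are $\Or(1)$, $\Or(\lambda)$ and $\Or(\lambda)$.

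The translates of each $\mathsf q^i$ add up to zero, because momentum and energy are conserved:
\[
[H_0,\dG(\tilde p)]=0,\qquad[W,\dG(\tilde p)]=0,\qquad[W,H_0]+[H,W]=0.
\]
If $\mathsf q^i=\sum c_\mu\mu$, this means that the $c_\mu$ add up to zero over each translation class. Let $n_\mu$ be the first site of $\mu$. For finitely supported $f$ we then have $\sum_{x,\mu}c_\mu f(x+n_\mu)\mu_x=0$, that is,
\[
\sum_xf(x)\mathsf q^i_x=\sum_{x,\mu}c_\mu\big(f(x)-f(x+n_\mu)\big)\mu_x.
\]
Hence in each term of $\mathcal R$ we may replace $b(r)$ by $b(r)-b(r\pm n_\mu)$. This difference is at most $C\ell_\mu^2g(r)$, by \eqref{eq:g} and \eqref{eq:b}. Each term has a factor of size $\Or(\lambda)$ which consists of collision monomials. So \eqref{eq:prod2} gives
\begin{equation}\label{eq:rem}
|\jb{\psi,\mathcal R\psi}|\leq C_\theta|\lambda|\,\mathcal D.
\end{equation}

\emph{Step 2: the free term.} The one-body part of $M_0$ is scalar and translation invariant, so it commutes with $H_0$. With $u=u_\psi$, the two-body part gives
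\begin{equation}\label{eq:twobody}
\jb{\psi,\iu[H_0,M_0]\psi}=\sum_i\big\langle u,\ (\tilde p_1)_i\circ\big(\omega_2\circ\iu[\Sigma,b_i(r)]\big)\,u\big\rangle.
\end{equation}
Here the subscripts $1,2$ indicate evaluation at $p_1,p_2$. We also write $v:=\nabla\omega$.

Call a Fourier multiplier $f$ on $\Z^{2d}$ \emph{regular} if its convolution kernel obeys $\sum_n|\hat f(n)|\jb n^8\leq C$. This holds if $f$ is bounded in $C^{s-2}(\T^{2d})$. By \eqref{eq:g}, regular multipliers are bounded on the spaces weighted by $g^{\pm1/2}$ and $\tilde g^{\pm1/2}$. Let $\Or(\tilde g)$ stand for an operator $\tilde g^{1/2}O\tilde g^{1/2}$ with $\norm O\leq C$. For regular $f,f'$ we claim that
\begin{equation}\label{eq:symb}
\iu[\Sigma,b_i]=\sum_j(v_1-v_2)_j\circ\nabla_jb_i+\Or(\tilde g),\qquad[f,[f',\nabla_jb_i]]=\Or(\tilde g).
\end{equation}
Regard $b_i$ as a function on $\R^{2d}$. The kernel of the first remainder at $X,Y\in\Z^{2d}$ is
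\[
\iu\hat\Sigma(X-Y)\Big(b_i(Y)-b_i(X)-\tfrac12(Y-X)\cdot\big(\nabla b_i(X)+\nabla b_i(Y)\big)\Big).
\]
By the trapezoid rule, \eqref{eq:g} and \eqref{eq:b}, the bracket is at most $C\jb{X-Y}^6\tilde g(X)^{1/2}\tilde g(Y)^{1/2}$. The kernel of the double commutator is a sum, over $n+n'=X-Y$, of $\hat f(n)\hat f'(n')$ times a second difference of $\nabla_jb_i$. This difference is at most $C\jb n^4\jb{n'}^4\tilde g(X)^{1/2}\tilde g(Y)^{1/2}$. Schur's test now proves \eqref{eq:symb}.

For commuting $f,f'$ and any $\phi$ one has the identities
\[
f\circ(f'\circ\phi)=(ff')\circ\phi-\tfrac14[f,[f',\phi]],\qquad\tfrac12(f\phi f'+f'\phi f)=(ff')\circ\phi-\tfrac12[f,[f',\phi]].
\]
By the first one, the operator in \eqref{eq:twobody} equals $\sum_{i,j}\big((\tilde p_1)_i\,\omega_2\,(v_1-v_2)_j\big)\circ\nabla_jb_i+\Or(\tilde g)$. The amplitude $u$ is antisymmetric and $\nabla b$ is even, so we may symmetrize the multiplier in $1,2$. It becomes $\frac12D_i'D_j$, where
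\[
D:=\sqrt{\omega_1\omega_2}\,(v_1-v_2),\qquad D':=\sqrt{\omega_1\omega_2}\,\Big(\frac{\tilde p_1}{\omega_1}-\frac{\tilde p_2}{\omega_2}\Big).
\]
The second identity then gives
\begin{equation}\label{eq:main}
\jb{\psi,\iu[H_0,M_0]\psi}\geq\tfrac12\operatorname{Re}\jb{D'u,(\nabla b)Du}-C\mathcal E.
\end{equation}

On $2B\times2B$, let $J$ and $J'$ be the averages of the Jacobian matrices of $v$ and of $p/\omega$ over the segment from $p_2$ to $p_1$. On $B\times B$ we have
\[
D=\sqrt{\omega_1\omega_2}\,J\,(p_1-p_2),\qquad D'=\sqrt{\omega_1\omega_2}\,J'\,(p_1-p_2).
\]
Now $\nabla\omega_0=p/\omega_0$ and $\nabla^2\omega_0\geq c$ on $2B$, while $\norm{\omega-\omega_0}_{C^s}\leq C|\lambda|$. Hence $J^{-1}=\Or(1)$ and $J'J^{-1}-1=\Or(\lambda)$ in $C^{s-2}$. The symbol $\ex^{\iu(p_1-p_2)_j}-1$ of $\partial_j$ is a smooth multiple of $(p_1-p_2)_j$. The Fourier transform of $u$ is supported in $B\times B$, so we may insert $\chi(p_1)\chi(p_2)$ and write
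\[
D'u=Du+\lambda fDu,\qquad\partial u=f'Du,
\]
with regular matrix multipliers $f,f'$. By \eqref{eq:b} and \eqref{eq:convex}, for small $|\lambda|$,
\begin{align*}
\operatorname{Re}\jb{D'u,(\nabla b)Du}&\geq\big(\tfrac14-C|\lambda|\big)\norm{g^{1/2}Du}^2-CLT^{-3/4}\norm u^2\\
&\geq c\norm{g^{1/2}\partial u}^2-CLT^{-3/4}\norm u^2.
\end{align*}

\emph{Step 3: choice of the constants.} Combining the last bound with \eqref{eq:main}, \eqref{eq:rem} and \eqref{eq:hardy}, we get
\[
\jb{\psi,\iu[H,M]\psi}\geq(c-C\theta-C_\theta|\lambda|)\,\mathcal D-CL^{-\theta/2}\norm{\jb r^{-1-\theta/4}u}^2-CLT^{-3/4}\norm{N\psi}^2.
\]
We choose first $\theta$ and then $\lambda_0$ so that the bracket is at least $c/2$. Since $\mathcal D\geq\norm{G\psi}^2$, the proof is complete.
\end{proof}

From now on $\theta$ and $\lambda_0$ are fixed. No energy was involved in their choice.

\subsection{Proof of Theorem \ref{thm:main}(a)}
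Let $\psi=R(z)\Psi$ with \eqref{eq:setup}. The vectors $\psi$ and $(H-\xi)\psi$ lie in $\F_E$, and their norms are at most $\eps^{-1}$ and $1$. By \eqref{eq:Mbound},
\[
|\jb{\psi,\iu[H,M]\psi}|\leq2|\jb{(H-\xi)\psi,M\psi}|\leq C_ELT^{1/4}\eps^{-1}.
\]
We insert this in Proposition \ref{prop:virial}. The middle term there is bounded by \eqref{eq:tail} with $t=0$, $\gamma=1+\theta/4$ and $\beta=1+\theta/8$. This gives
\[
\norm{G\psi}^2\leq C_E\Big(LT^{1/4}\eps^{-1}+LT^{-3/4}\eps^{-2}+L^{-\theta/2}\big(\eps^{-1}+\norm{G\psi}^2\big)\Big).
\]
Choose $L=L(E)$ with $C_EL^{-\theta/2}\leq1/2$, and $T=L/\eps$. We obtain, for every $E$,
\begin{equation}\label{eq:weak}
Q_E(\eps)\leq C_E\,\eps^{-1/4},\qquad0<\eps\leq1.
\end{equation}

It remains to remove the factor $\eps^{-1/4}$. Let $\eps\leq\delta\leq1$ and $z':=\xi+\iu\delta$. For $|y|\leq2E+3$ one has
\[
|y-\iu\delta|^{-1}\leq C_E\int_{\delta/2}^1\frac{\di\eps'}{y^2+\eps'^2}.
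\]
To see this, integrate only over $[a/2,a]$, where $a=\min(1,\max(|y|,\delta))$. The spectral theorem and \eqref{eq:weak} therefore give
\[
\big\|G|R(z')|^{1/2}\Pi_{E+2}\big\|^2\leq C_E\int_{\delta/2}^1\frac{\di\eps'}{\eps'}\,Q_{E+2}(\eps')\leq C_E\delta^{-1/4}.
\]
On the range of $1-\Pi_{E+2}$ we have $|R(z')|\leq C_E(H+1)^{-1}$, and $G(H+1)^{-1/2}$ is bounded. So the same estimate holds without the projection. Using it twice, together with \eqref{eq:form}, we find
\begin{equation}\label{eq:GRW}
\norm{GR(z')W\phi}\leq C_E\delta^{-1/4}\norm{G\phi},\qquad\phi\in\F\cap D(N).
\end{equation}

The two resolvent identities give
\[
\psi=R(z')\Psi+(z-z')\big(1-R(z')W\big)R_0(z')\psi.
\]
Since $|z-z'|\leq\delta$, it follows from \eqref{eq:GRW} that
\[
\norm{G\psi}\leq C_E\delta^{-1}+C_E\delta^{3/4}\norm{GR_0(z')\psi}.
\]
Here the tail of the Volterra kernel enters. The pair amplitude of $\ex^{-\iu tH_0}\psi$ is $\ex^{-\iu tH_0}K(t)u_\psi$. Hence \eqref{eq:tail}, with $\gamma=d$ and $\beta=3/2$, yields
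\[
\norm{GR_0(z')\psi}\leq\int_0^\infty\di t\,\ex^{-\delta t}\norm{\jb r^{-d}K(t)u_\psi}\leq C_E\big(\delta^{-1}\eps^{-1/2}+\delta^{-1/2}\norm{G\psi}\big).
\]
Altogether,
\[
\norm{G\psi}\leq C_E\delta^{-1}\eps^{-1/2}+C_E\delta^{1/4}\norm{G\psi}.
\]
The contraction constant is now $C_E\delta^{1/4}$, and we make it at most $1/2$ by choosing $\delta=\delta(E)$. This proves $Q_E(\eps)\leq C_E$ for $\eps\leq\delta$. The range $\delta\leq\eps\leq1$ is covered by \eqref{eq:weak}.

Kato's smoothness theorem \cite[Theorem XIII.25]{RS} states that, for a bounded operator $A$,
\[
\int_\R\di t\,\norm{A\ex^{-\iu tH}\Psi}^2\leq C\norm\Psi^2\sup_{\xi\in\R,\,\eps>0}\eps\norm{AR(\xi+\iu\eps)}^2,
\]
with a universal constant. The choice $A=G\Pi_E$ gives (a). \qed

\subsection{Proof of Theorem \ref{thm:main}(b),(c)}
Put $U(t):=\ex^{\iu tH_0}\ex^{-\iu tH}$. For $\Phi,\Psi\in\F\cap D(N)$, inequality \eqref{eq:form} gives
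\begin{equation}\label{eq:cook}
|\jb{\Phi,(U(t_2)-U(t_1))\Psi}|\leq C|\lambda|\int_{t_1}^{t_2}\di t\,\norm{G\ex^{-\iu tH_0}\Phi}\,\norm{G\ex^{-\iu tH}\Psi}.
\end{equation}
By \eqref{eq:free}, the first factor has norm at most $C\norm{N\Phi}$ in $L^2(\R)$. Let $\Psi\in\F_E$. Then (a) shows that $1_{[0,E']}(H_0)U(t)\Psi$ converges in norm as $t\to\pm\infty$, for every $E'$. Since $\norm{H_0U(t)\Psi}\leq C\norm{H\Psi}$, the complementary part is $\Or(1/E')$ uniformly in $t$. So $U(t)$ converges strongly.

Exchanging the roles of $H$ and $H_0$ shows that $U(t)^*$ converges strongly too. The two limits are isometries and are inverse to each other. Hence $\Omega_\pm$ are unitary. The formula for the Haag--Ruelle states follows from $H\Omega=0$.

The intertwining relation follows from the definition of $\Omega_\pm$. Both $H$ and $H_0$ commute with the momentum, by Lemma \ref{lem:vac}(i). Finally, $\omega$ is strictly convex on $B$, so $\nabla\omega$ vanishes at no more than one point of $B$. Thus $H_0$ is absolutely continuous on every sector with at least one particle, and (c) follows. \qed

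\section{Proofs of the corollaries}\label{sec3}

\subsection{Proof of Corollary \ref{cor:born}}
By intertwining, $\Omega_-\Psi\in\F_E$ for some $E$ independent of $\lambda$. The function $\jb{\Phi,U(t)\Omega_-\Psi}$ tends to $\jb{\Phi,\mathcal S\Psi}$ at $+\infty$ and to $\jb{\Phi,\Psi}$ at $-\infty$. Therefore
\[
\jb{\Phi,(\mathcal S-1)\Psi}=-\iu\int_\R\di t\,\jb{\ex^{-\iu tH_0}\Phi,W\ex^{-\iu tH}\Omega_-\Psi}.
\]
By Lemma \ref{lem:vac}(i), \eqref{eq:form}, \eqref{eq:free} and Theorem \ref{thm:main}(a), we may replace $W$ by $\lambda V\col$ at a cost $\Or(\lambda^2)$.

The tails of $\int\di t\,\norm{G\ex^{-\iu tH_0}\Phi}^2$ are small uniformly in $\lambda$. To see this, approximate $u_\Phi$ by a finitely supported element of $\mathcal K$, and use \eqref{eq:free} and Lemma \ref{lem:disp}. So it suffices to pass to the limit on bounded time intervals. Applying \eqref{eq:cook} on $(-\infty,0]$ to the vectors $\Psi$ and $\Omega_-\Psi$ gives $\jb{\Psi,\Omega_-\Psi}=\norm\Psi^2+\Or(\lambda)$. Hence $\Omega_-\Psi\to\Psi$. Both propagators converge strongly to $\ex^{-\iu t\dG(\omega_0)}$, and $V\col$ is bounded on each $n$-particle sector. Dominated convergence now proves \eqref{eq:born}.

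For the second assertion take $\Psi=a^*(f_1')a^*(f_2')\Omega$ and $\Phi=a^*(f_1)\cdots a^*(f_k)\Omega$. Here $f_i,f_j'$ are smooth non-negative bumps around the given momenta, carrying the given internal indices. Put $\Delta:=\sum\omega_0(p_i)-\sum\omega_0(p_j')$. Since $\nabla\omega_0(p_1')\neq\nabla\omega_0(p_2')$, the gradient of $\Delta$ along the subspace $\sum p_i=\sum p_j'$ does not vanish at the given point. So the right-hand side of \eqref{eq:born} is a non-zero multiple of
\[
\int\di p\,\di p'\,V_{k2}(p;p')\prod_if_i(p_i)\prod_jf_j'(p_j')\ \delta\Big(\sum_ip_i-\sum_jp_j'\Big)\,\delta(\Delta).
\]
This integral does not vanish if the bumps are narrow enough. \qed

\subsection{Proof of Corollary \ref{cor:nbody}}
Here $V=V\col$, so $H=\dG(\omega_0)+\lambda V$. The Fock space over $L^2(\R^d;\C^q)$ is the tensor product of $\F$ and the Fock space of the modes outside $B$. The two dynamics agree on the second factor. Hence the wave operators are $\Omega_\pm\otimes1$. They are unitary and commute with the number operator, so they restrict to unitaries on each sector. \qed

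\appendix

\section{Existence of the dynamics and of the physical vacuum}\label{Ap1}

\subsection{The choice of units}\label{Ap1a}
For $h>0$ consider the $(2\pi/h)$-periodic function
\[
\omega^h(p):=\Big(m^2+2h^{-2}\sum_j(1-\cos hp_j)\Big)^{1/2}.
\]
The binomial series shows that all its non-constant Fourier coefficients are non-positive. So the constant coefficient exceeds the sum of the moduli of the others by $\omega^h(0)=m$.

Add to $\omega^h$ the periodization of $\zeta(p/2\kappa)\big(\sqrt{m^2+|p|^2}-\omega^h(p)\big)$. This correction has a fixed compact support and tends to zero with all derivatives as $h\to0$. Its Fourier coefficients are therefore $o(1)\,h^d\jb{hn}^{-d-1}$, and the sum of their moduli is $o(1)$.

We fix a small $h$ and take it as the unit of length and time. Then $\kappa\leq1/2$, and the corrected function $\omega_0$ equals $\sqrt{m^2+|p|^2}$ on $2B$. If $\eta$ is small enough, it satisfies
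\begin{equation}\label{eq:dominant}
\sum_{n\neq0}|\hat\omega_0(n)|(1+\eta|n|)^s\leq\hat\omega_0(0)-m/2.
\end{equation}

\subsection{The energy denominators}
The part of type $(k,l)$ of an interaction $A$ has a momentum kernel. This is a continuous function on the subset $\sum p_i\equiv\sum p_j'$ of $\T^{d(k+l)}$. We call $A$ \emph{admissible} if every kernel vanishes unless all momenta lie in $B$ and $\sum p_i=\sum p_j'$ in $\R^d$. Equivalently, $A$ commutes with $\dG(\tilde p)$, and with $a(f)$ and $a^*(f)$ for every smooth $f$ which vanishes on $B$. This condition is closed, and $V$ satisfies it. By the Jacobi identity it is preserved under commutators.

\begin{lemma}\label{lem:hom}
There is a linear map $\mathcal I$ on the admissible interactions with $A=A\pol$, such that $\iu[\mathcal IA,\dG(\omega_0)]=A$ and $\norm{\mathcal IA}'_\varrho\leq C\norm A_\varrho$ for $2\leq\varrho\leq5$.
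\end{lemma}

\begin{proof}
The map $\mathcal I$ divides each kernel by $-\iu\Delta$, where $\Delta=\sum\omega_0(p_i)-\sum\omega_0(p_j')$. By taking adjoints it suffices to treat $l\leq1$ and $k\geq2$. Then $k\leq|\mu|\leq k+1$, so we may replace $\varrho^{|\mu|}$ by $\varrho^k$ in the norms.

Multiplication of a kernel by $\ex^{\iu n\cdot p_i}$ or $\ex^{\iu n\cdot p_j'}$ shifts one site by $\pm n$. It therefore has norm at most $(1+\eta|n|)^s$. By \eqref{eq:dominant}, multiplication by $\Delta-(k-l)\hat\omega_0(0)$ has norm at most $(k+l)(\hat\omega_0(0)-m/2)$. For $k\geq8\hat\omega_0(0)/m$, the Neumann series shows that division by $\Delta$ has norm at most $4/(km)$. This compensates the factor $|\mu|$.

Finitely many types remain. On the compact set which supports their kernels we have
\[
\sum_i\omega_0(p_i)\geq\Big(k^2m^2+\Big|\sum_ip_i\Big|^2\Big)^{1/2},
\]
so $\Delta>0$ there. On this set $1/\Delta$ agrees with a smooth periodic function, and the Fourier series of that function defines a bounded operator.
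\end{proof}

\subsection{The flow in the coupling constant}
Let $\mathcal X_\varrho$ be the Banach space of admissible interactions with the norm $\norm\cdot'_\varrho$. We look for interactions $X,Y,Z$ depending on $\lambda$ such that $Z(0)=0$, $Y(0)=V$ and
\begin{equation}\label{eq:flow}
\frac{\di Z}{\di\lambda}=Y+\iu[X,\dG(\omega_0)+Z],\qquad\frac{\di Y}{\di\lambda}=\iu[X,Y],\qquad X=-\mathcal I\big(Y+\iu[X,Z]\big)\pol.
\end{equation}
In view of the third equation, the first one reads $\di Z/\di\lambda=A-A\pol$, where $A=Y+\iu[X,Z]$. Hence $Z\pol=0$.

By \eqref{eq:comm} and Lemma \ref{lem:hom}, there is $a>0$ such that the third equation is a contraction for $X\in\mathcal X_\varrho$ whenever $\norm Z'_\varrho+\norm{Y-V}'_\varrho<a$. On this ball its solution is a bounded, Lipschitz and holomorphic function of $(Z,Y)$, uniformly in $\varrho$. So \eqref{eq:flow} is an equation $\di w/\di\lambda=\Xi(w)$, $w(0)=0$, for $w=(Z,Y-V)$. By \eqref{eq:comm}, for $3<\varrho'<\varrho\leq5$ and $w_1,w_2$ in the ball,
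\[
\norm{\Xi(w_1)-\Xi(w_2)}'_{\varrho'}\leq\frac C{\varrho-\varrho'}\norm{w_1-w_2}'_\varrho,\qquad\norm{\Xi(0)}'_{\varrho'}\leq\frac C{5-\varrho'}.
\]
These are the hypotheses of the abstract Cauchy--Kovalevskaya theorem \cite{Nir,Nis}. It provides $c>0$ and a unique solution which stays in the ball of $\mathcal X_\varrho^2$ for $|\lambda|<c(5-\varrho)$. The solution is holomorphic in $\lambda$ because $\Xi$ is holomorphic. We take $\varrho=4$, put $W:=Z\col$, and write the part of $Z$ of type $(1,1)$ as $\dG(\omega-\omega_0)$. Since $Z=\lambda(V-V\pol)+\Or(\lambda^2)$, Lemma \ref{lem:vac}(i) follows.

So far $\omega$ is matrix valued. If $V=V\col$, the solution is $X=0$, $Y=V$, $Z=\lambda V$, and so $\omega=\omega_0$. In general, each Taylor coefficient of $X,Y,Z$ arises from $V$ by finitely many operations of three kinds: brackets $\iu[\cdot,\cdot]$, selections of types, and divisions by $-\iu\Delta$. On admissible kernels the bracket is given by Wick's theorem, with the contracted momenta integrated over $B$. All three operations commute with taking adjoints. They also commute with the symmetries, since $B$ and $\omega_0|_B$ are invariant under $O(d)$. Hence $X,Y,Z$ are symmetric for real $\lambda$, and $\omega(p)$ commutes with $\mathsf u(p)$ whenever $Op=p$. By Assumption \ref{as:main} and Schur's lemma, $\omega(p)$ is a real scalar.

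\subsection{Proof of Lemma \ref{lem:vac}(ii),(iii)}\label{Ap1d}
For a monomial $\mu=a_z^*\nu a_{z'}$, the bounds \eqref{eq:elem} give $\norm{\sum_x\mu_x\psi}^2\leq(1+|\mu|)\norm{N\psi}^2$. Since $\mu$ changes $N$ by at most $|\mu|$, we get
\[
\norm{N^nW\psi}\leq C|\lambda|\norm{N^{n+1}\psi},\qquad n=0,1.
\]
Also $\pm W\leq C|\lambda|N$ by \eqref{eq:form}, and $\omega\geq m/3$ for small $|\lambda|$. The Kato--Rellich theorem gives the self-adjointness of $H$, and the inequalities in (ii) follow. The Neumann series for $(H+1)^{-1}$ also converges as a map from $D(N)$ to $D(N^2)$. Hence $D(H^2)=D(N^2)$.

Let $\A_\varrho$ be the space of all series $\sum c_\mu\mu$ with $\sum|c_\mu|\varrho^{|\mu|}<\infty$. It is dense in the CAR algebra over $\ell^2(\Z^d;\C^q)$. As in \eqref{eq:comm}, the derivation $\delta_A:=\iu[A,\cdot\,]$ maps $\A_\varrho$ to $\A_{\varrho'}$ with norm at most $C\norm A'_\varrho/(\varrho-\varrho')$. A product of $n$ such derivations therefore has norm at most $(Cn/(\varrho-\varrho'))^n$, and Dyson series converge over short intervals. For symmetric interactions their sums are limits of inner automorphisms, obtained by truncating to a finite volume. They thus extend to automorphisms, as in \cite[Theorem 6.2.4]{BR}. This defines $\tau_t^\lambda$ for small $t$, and then for all $t$ by the group law. It also defines $\alpha_\lambda$ through
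\[
\frac{\di}{\di\lambda}\alpha_\lambda=\delta_{X(\lambda)}\alpha_\lambda,\qquad\alpha_0=\mathrm{id}.
\]

Consider on $\A_4$ the maps
\[
\Lambda_1:=\alpha_\lambda\delta_V-\delta_Y\alpha_\lambda,\qquad\Lambda_2:=\alpha_\lambda\delta_{\dG(\omega_0)+\lambda V}-\delta_{\dG(\omega_0)+Z}\,\alpha_\lambda.
\]
They vanish at $\lambda=0$. From $[\delta_X,\delta_A]=\delta_{\iu[X,A]}$ and \eqref{eq:flow} we get
\[
\frac{\di\Lambda_1}{\di\lambda}=\delta_X\Lambda_1,\qquad\frac{\di\Lambda_2}{\di\lambda}=\delta_X\Lambda_2+\Lambda_1.
\]
Iterating these equations shows that $\Lambda_1=\Lambda_2=0$ for small $|\lambda|$. Summing the exponential series for small $t$, we see that $\alpha_\lambda\tau_t^\lambda\alpha_\lambda^{-1}$ is the group generated by $\delta_{H_0+W}$. Elements $O\in\A_3$ preserve $D(N)$ and satisfy $\iu[H,O]=\delta_{H_0+W}O$ there. So this group is implemented by $\ex^{\iu tH}$.

It remains to return from the lattice to $\mathfrak h$. Let $f\in\mathfrak h^\perp$. By admissibility and density, $\alpha_\lambda$ fixes $a(f)$, and both dynamics map $a(f)$ to $a(\ex^{\iu t\omega_0}f)$. Hence $\ex^{\iu tH}$ preserves the common kernel of these operators, which is $\F$. The automorphisms also preserve the relative commutant of the even part of the CAR algebra over $\mathfrak h^\perp$. Since $\mathfrak h^\perp$ has infinite dimension, this commutant is $\A$, see \cite[\S4]{AM}. \qed

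\section{Dispersive estimates for the free pair}\label{Ap2}

\begin{lemma}\label{lem:disp}
Let $1<\beta\leq3/2$ and $\gamma>\beta$, and let $k_t$ be the convolution kernel of $\ex^{-\iu t\omega}\chi$. Uniformly in $y,n\in\Z^d$ and in small $\lambda$,
\[
\sum_x\jb{x-y}^{-2\gamma}|k_t(x-n)|^2\leq C\jb t^{-2\beta},\qquad\norm{\jb r^{-\gamma}K(t)\jb{r-n}^{-\gamma}}\leq C\jb t^{-\beta}.
\]
The same bounds hold with $\chi^2$ in place of $\chi$.
\end{lemma}

\begin{proof}
Use the coordinates $(r,y)$ on $\Z^{2d}$ and take the Fourier transform in $y$. At total momentum $\bar p$, the operator $K(t)$ becomes a convolution in $r$. In both cases we thus have a convolution kernel
\[
k(x)=(2\pi)^{-d}\int\di p\,\ex^{\iu p\cdot x-\iu t\phi(p)}f(p).
\]
Either $\phi=\omega$ and $f=\chi$, or $\phi(p)=\omega(p)+\omega(\bar p-p)$ and $f(p)=\chi(p)\chi(\bar p-p)$. Since $\kappa\leq1/2$, the amplitude $f$ is supported in a single convex set, namely $2B$ or $2B\cap(\bar p-2B)$. On this set $\nabla^2\phi\geq c$.

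Let $t\geq1$; the case $t\leq-1$ is its complex conjugate. Put $\Theta(p):=\phi(p)-p\cdot x/t$ and $\Lambda:=\jb{\sqrt t\,\nabla\Theta}$. The operator $\Lambda^{-2}(1+\iu\nabla\Theta\cdot\nabla)$ leaves $\ex^{-\iu t\Theta}$ unchanged. Its first order coefficient is $\Or(t^{-1/2}\Lambda^{-1})$, and each derivative of a coefficient costs at most a factor $C\sqrt t$. So every integration by parts gains a factor $\Lambda^{-1}$. After $d+1$ steps,
\[
|k(x)|\leq C\int_{\operatorname{supp}f}\di p\,\Lambda^{-d-1}\leq Ct^{-d/2}.
\]
In the last step we changed variables to $\nabla\Theta(p)$. By convexity this map is injective, with Jacobian at least $c^d$.

Convolution with $k$ thus has norm at most $C\jb t^{-d/2}$ from $\ell^1$ to $\ell^\infty$, and norm at most one on $\ell^2$. By the Riesz--Thorin theorem its norm from $\ell^{\rho'}$ to $\ell^\rho$ is at most $C\jb t^{-\beta}$, where $1/\rho=1/2-\beta/d$ and $\rho'$ is the conjugate exponent. Since $\jb\cdot^{-\gamma}\in\ell^{d/\beta}$, H\"older's inequality gives both assertions.
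\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Al} S. Albeverio: Scattering theory in a model of quantum fields I. J. Math. Phys. {\bf14} (1973).

\bibitem{AM} H. Araki, H. Moriya: Equilibrium statistical mechanics of fermion lattice systems. Rev. Math. Phys. {\bf15} (2003).

\bibitem{BDN} S. Bachmann, W. Dybalski, P. Naaijkens: Lieb--Robinson bounds, Arveson spectrum and Haag--Ruelle scattering theory for gapped quantum spin systems. Ann. Henri Poincar\'e {\bf17} (2016).

\bibitem{BM1} D. D. Botvich, V. A. Malyshev: Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas. Commun. Math. Phys. {\bf91} (1983).

\bibitem{BM2} D. D. Botvich, V. A. Malyshev: A proof of asymptotic completeness, uniformly in the number of particles. Math. USSR-Izv. {\bf36} (1991).

\bibitem{BR} O. Bratteli, D. W. Robinson: {\it Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed. Springer (1997).

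\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao: Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. Comm. Pure Appl. Math. {\bf57} (2004).

\bibitem{CD} M. Combescure, F. Dunlop: Three-body asymptotic completeness for $P(\varphi)_2$ models. Commun. Math. Phys. {\bf85} (1982).

\bibitem{CM} H. D. Cornean, G. Marcelli: On the self-consistent Landauer--B\"uttiker formalism. arXiv:2309.01564.

\bibitem{De} J. Derezi\'nski: Asymptotic completeness of long-range $N$-body quantum systems. Ann. of Math. {\bf138} (1993).

\bibitem{DG} J. Derezi\'nski, C. G\'erard: Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians. Commun. Math. Phys. {\bf213} (2000).

\bibitem{DoM} B. Dodson, J. Murphy: A new proof of scattering below the ground state for the non-radial focusing NLS. Math. Res. Lett. {\bf25} (2018).

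\bibitem{DyG} W. Dybalski, C. G\'erard: Towards asymptotic completeness of two-particle scattering in local relativistic QFT. Commun. Math. Phys. {\bf326} (2014).

\bibitem{DyM} W. Dybalski, J. S. M{\o}ller: The translation invariant massive Nelson model III. Asymptotic completeness below the two-boson threshold. Ann. Henri Poincar\'e {\bf16} (2015).

\bibitem{Fa} L. D. Faddeev: On the separation of self-action and scattering effects in perturbation theory. Dokl. Akad. Nauk SSSR {\bf152} (1963).

\bibitem{FGS} J. Fr\"ohlich, M. Griesemer, B. Schlein: Asymptotic completeness for Compton scattering. Commun. Math. Phys. {\bf252} (2004).

\bibitem{Gr} G. M. Graf: Asymptotic completeness for $N$-body short-range quantum systems: a new proof. Commun. Math. Phys. {\bf132} (1990).

\bibitem{GS} O. W. Greenberg, S. S. Schweber: Clothed particle operators in simple models of quantum field theory. Nuovo Cimento {\bf8} (1958).

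\bibitem{Ha} R. Haag: Quantum field theories with composite particles and asymptotic conditions. Phys. Rev. {\bf112} (1958).

\bibitem{IO} R. J. Iorio, M. O'Carroll: Asymptotic completeness for multi-particle Schr\"odinger Hamiltonians with weak potentials. Commun. Math. Phys. {\bf27} (1972).

\bibitem{Kr} J. Kruse: Mourre theory and asymptotic observables in local relativistic quantum field theory. arXiv:2311.18680.

\bibitem{La} R. Lavine: Commutators and scattering theory I. Repulsive interactions. Commun. Math. Phys. {\bf20} (1971).

\bibitem{Le} G. Lechner: Construction of quantum field theories with factorizing S-matrices. Commun. Math. Phys. {\bf277} (2008).

\bibitem{LY} E. H. Lieb, H.-T. Yau: The stability and instability of relativistic matter. Commun. Math. Phys. {\bf118} (1988).

\bibitem{Nir} L. Nirenberg: An abstract form of the nonlinear Cauchy--Kowalewski theorem. J. Differential Geom. {\bf6} (1972).

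\bibitem{Nis} T. Nishida: A note on a theorem of Nirenberg. J. Differential Geom. {\bf12} (1977).

\bibitem{RS} M. Reed, B. Simon: {\it Methods of Modern Mathematical Physics IV}. Academic Press (1978).

\bibitem{RoS} G. Rozenblum, M. Solomyak: On the spectral estimates for the Schr\"odinger operator on $\Z^d$, $d\geq3$. J. Math. Sci. {\bf159} (2009).

\bibitem{Ru} D. Ruelle: On the asymptotic condition in quantum field theory. Helv. Phys. Acta {\bf35} (1962).

\bibitem{SS} I. M. Sigal, A. Soffer: The $N$-particle scattering problem: asymptotic completeness for short-range systems. Ann. of Math. {\bf126} (1987).

\bibitem{SZ} T. Spencer, F. Zirilli: Scattering states and bound states in $\lambda P(\varphi)_2$. Commun. Math. Phys. {\bf49} (1976).

\end{thebibliography}

\end{document}
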